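\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\eps}{\epsilon}
\newcommand{\M}{\mathrm{M}}
\newcommand{\bd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
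\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}

\title[Convergence rate for renormalized solutions]{A convergence rate in the incompressible limits of renormalized solutions to the Vlasov-Poisson-Boltzmann and Boltzmann equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Vlasov-Poisson-Boltzmann and Boltzmann equations on the torus, with kernels of hard sphere type, we prove a quantitative form of the Golse--Saint-Raymond theorem. If the initial relative entropy is $O(\eps^2)$, the coarse-grained incompressible moments of the DiPerna-Lions solutions satisfy the Navier-Stokes-Fourier(-Poisson) equations and Leray's energy inequality up to an error $\eps^{1/3}|\ln\eps|^\ell$, on every bounded time interval. The data need not be small, smooth or well prepared, and the fluid solution may be singular. The estimate also holds at large Reynolds number. For Knudsen number $\eps^q$, $1<q<5/3$, it yields the incompressible Euler limit with nontrivial temperature, without any a priori assumption on large velocities. It also bounds the sensitivity to random data and kernels uniformly in the viscosity. The proof controls the conservation defects by compensated integrability and uses no velocity averaging.
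\end{abstract}
\maketitle

\section{Introduction}

\subsection{Vlasov-Poisson-Boltzmann system}
A rarefied gas of electrons in a fixed uniform background of ions obeys the Vlasov-Poisson-Boltzmann (VPB) system
\begin{equation}\label{vpb}
\partial_tf+v\cdot\nabla_xf+\nabla_x\phi\cdot\nabla_vf=\Q(f,f),\qquad
\Delta_x\phi=\iota\Big(\int_{\R^3}f\bd v-1\Big),
\end{equation}
with $\iota=1$. Here $f(t,x,v)\ge0$, $x\in\T=\R^3/\mathbb Z^3$ and $v\in\R^3$. We also allow $\iota=0$, which is the Boltzmann equation. With $w=v-v_*$ and $\mathrm d\omega$ the uniform probability measure on $\mathbb S^2$, the collision operator is
\[
\Q(f,f)=\int_{\R^3\times\mathbb S^2}(f'f_*'-ff_*)\,|w|\,b\big(\tfrac{w}{|w|}\cdot\omega\big)\bd\omega\bd v_*,
\]
where $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\tfrac{v+v_*}2+\tfrac{|w|}2\omega,\qquad v'_*=\tfrac{v+v_*}2-\tfrac{|w|}2\omega .
\]
Hard spheres correspond to constant $b$. The reference equilibrium is $\M=(2\pi)^{-3/2}e^{-|v|^2/2}$.

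Two Cauchy theories are available. Near $\M$ there are unique classical solutions \cite{Guo}. For data with finite mass, energy and entropy there are the renormalized solutions of DiPerna and Lions \cite{DL}, extended to VPB in \cite{Lions,Mi}. This paper concerns the second class and has two aims. One is to obtain a rate in its incompressible limits. The other is to measure how these limits respond to uncertain data and kernels.

\subsection{Incompressible limits}
For small and well prepared classical solutions, Briant \cite{Br} found a rate in the Navier-Stokes limit of the Boltzmann equation. Jiang and Zhang \cite{JZ}, whose paper is our starting point, proved the rate $(\eps|\ln\eps|)^{1/2}$ from VPB to the Navier-Stokes-Fourier-Poisson (NSFP) system without Hilbert expansion; see also \cite{GJL,LYZ}. Large data can be treated as long as the fluid solution stays regular \cite{GT,CGT}.

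To pass beyond that time one follows the program of Bardos, Golse and Levermore \cite{BGL}, which leads from renormalized solutions to Leray solutions. After the work of Lions and Masmoudi \cite{LM}, it was completed by Golse and Saint-Raymond \cite{GSR04,GSR09}. Levermore and Masmoudi \cite{LevM} included soft potentials, and Ars\'enio and Saint-Raymond \cite{ASR} included electromagnetic forces. These proofs rest on weak compactness and velocity averaging. We know of no quantitative version for general data, or past the life span of smooth fluid solutions.

The incompressible Euler limit of renormalized solutions is less complete. Saint-Raymond \cite{SR03} proved it for well prepared data without fluctuations of density or temperature. Her extension to general data \cite{SR09} assumes a control of large velocities which renormalized solutions are not known to have.

We prove a rate in the Golse--Saint-Raymond theorem, for arbitrary data and times (Theorem \ref{thm-rate}). From it we deduce the Euler limit with temperature, in a polynomial range of Reynolds numbers (Theorem \ref{thm-stab}).

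The obstacle to a rate is the \emph{conservation defect}. This is the momentum and energy exchanged in collisions between the bulk of the gas and the part of $f$ that renormalization discards. One can bound it using the mass of the discarded part. However, the entropy only shows that the mass in $\{f\ge R\M\}$ is $O(\eps^2/\ln R)$, and this gains no power of $\eps$. We use two observations instead.
\begin{enumerate}
\item The discarded part can collide with the bulk at a small cost in entropy only if it is spread out in every direction of velocity. Hence the defect is bounded by the entropy dissipation and the \emph{determinant} of the mass-momentum tensor of the discarded part (Section \ref{sec-coll}).
\item Up to force terms, the divergence of this tensor is the defect itself. Serre's compensated integrability inequality \cite{Se18,Se19} bounds the determinant by the divergence, and so closes the estimate (Section \ref{sec-apriori}).
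\end{enumerate}
Serre applied his inequality to the tensor of the whole distribution $f$. To our knowledge, its use for conservation defects is new. The splitting of $f$ into two parts and the passage from conservation laws to fluid equations follow \cite{BGL,GSR04,GSR09}.

\subsection{UQ for renormalized solutions}
Uncertainty quantification (UQ) asks how errors in the data and in the collision kernel affect the solution. Liu and Jin \cite{LJ} obtained estimates uniform in the Knudsen number, and \cite{JZ} extended them to VPB with a nontrivial fluid part. Both works concern small classical solutions which are differentiable in the random variable. Theorem \ref{thm-rand} needs only finite entropy and measurability, and its constant does not depend on the viscosity.

\section{Settings on the kernels and solutions}

\subsection{Scaling and linearization around Maxwellian}
Let $\eps$ be the Mach number and $\mu\eps$ the Knudsen number, so that the Reynolds number is of order $1/\mu$. The scaled system is
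\begin{equation}\label{scaled}
\eps\partial_tf+v\cdot\nabla_xf+\eps E\cdot\nabla_vf=\frac1{\mu\eps}\Q(f,f),\qquad
\eps E=\iota\nabla\Delta^{-1}(\varrho-1),\quad \varrho=\int f\bd v .
\end{equation}
The total mass is one, and $\Delta^{-1}$ annihilates constants. We write
\[
G=f/\M=1+\eps g_\eps,\qquad \hat v=1+|v|,\qquad \av g=\int g\M\bd v,\qquad |g|_2^2=\av{g^2},\qquad |g|_\Lambda^2=\av{\hat vg^2}.
\]
The measures $\M\M_*\bd\omega\bd v_*\bd v$ and $\mathrm d\lambda=|w|b\,\M\M_*\bd\omega\bd v_*\bd v$ are invariant under the usual collisional symmetries. Put $\jump g=g'+g'_*-g-g_*$. The linearized operator is
\[
\cL g=-\int\jump g\,|w|b\,\M_*\bd\omega\bd v_*,\qquad \av{g\cL g}=\tfrac14\int\jump g^2\bd\lambda .
\]
The orthogonal projection onto $\Ker\cL$ is $\cP g=\rho+u\cdot v+\theta\frac{|v|^2-3}2$. We call $(\rho,u,\theta)$ the moments of $g$, and set $g^\perp=g-\cP g$.

\subsection{Settings of kernels}
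The only assumption is that $b$ is measurable and, for some $K\ge1$,
\begin{equation}\label{kernel}
K^{-1}\le b\le K .
\end{equation}
Comparison with hard spheres \cite[Chapter 7]{CIP} gives
\begin{equation}\label{gap}
\av{g\cL g}\ge c_K|g^\perp|_\Lambda^2 .
\end{equation}
Let $A=v\otimes v-\frac{|v|^2}3I$ and $B=\frac{|v|^2-5}2v$. Let $\hat A,\hat B\in(\Ker\cL)^\perp$ solve $\cL\hat A=A$ and $\cL\hat B=B$. They grow at most polynomially, together with their gradients (Lemma \ref{lem-app}). By isotropy there are $\nu,\kappa>0$, depending on $b$, such that
\begin{equation}\label{iso}
\av{\hat A_{ij}A_{kl}}=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad \av{\hat B_iB_j}=\tfrac52\kappa\delta_{ij}.
\end{equation}
The mixed averages of $\hat A$ with $B$ and of $\hat B$ with $A$ vanish by parity.

\subsection{Renormalized solutions}
Let $h(y)=y\ln y-y+1$ and $H(f|F)=\iint h(f/F)F\bd v\bd x$. With $Y=GG_*$ and $Y'=G'G'_*$, define
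\[
\cE(t)=\frac{H(f(t)|\M)}{\eps^2}+\frac12\|E(t)\|_{L^2}^2,\qquad
D(t,x)=\frac14\int(Y'-Y)\ln\frac{Y'}Y\bd\lambda .
\]
Recall that $D\ge\int(\sqrt{Y'}-\sqrt Y)^2\bd\lambda$.

\begin{definition}\label{def}
A nonnegative $f\in C([0,\infty);L^1(\T\times\R^3))$ of mass one is an admissible solution of \eqref{scaled} with constant $C_0$ if the following hold.

(i) For each $\beta\in C^1([0,\infty))$ whose derivative $\dot\beta$ has compact support, in distributions,
\[
(\eps\partial_t+v\cdot\nabla_x+\eps E\cdot\nabla_v)\big(\M\beta(G)\big)=\frac{\dot\beta(G)}{\mu\eps}\Q(f,f)+\eps E\cdot v\,\M\big(G\dot\beta(G)-\beta(G)\big).
\]

(ii) For all $t\ge0$,
\[
\cE(t)+\frac1{\mu\eps^4}\int_0^t\!\!\int_{\T}D\le\cE(0)\le C_0 .
\]

(iii) There are a positive semidefinite matrix measure $\mathfrak m(t)$ and a vector measure $\mathfrak r(t)$ on $\T$, of total variation at most $C_0\eps^2$ for a.e.\ $t$, such that $J=\int vf\bd v$ satisfies
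\[
\eps\partial_t\varrho+\divg J=0,\qquad \eps\partial_tJ+\divg\Big(\int v\otimes vf\bd v+\mathfrak m\Big)=\eps E+\mathfrak r .
\]
\end{definition}

\begin{remark}
Conditions (i) and (ii) are the usual ones. For $\iota=0$, (iii) holds with $\mathfrak r=0$: it is the momentum law with defect measure of Lions and Masmoudi \cite{LM}, also used in \cite{SR03}. In Section \ref{sec-exist} we check that the standard construction gives (iii) for $\iota=1$ too. Thus (iii) places no restriction on the data. We do not assume local conservation of energy.
\end{remark}

\subsection{The fluid equations}
For $\bar\nu,\bar\kappa\ge0$, the NSFP system is
\begin{equation}\label{nsfp}
\begin{cases}
\partial_tu+u\cdot\nabla u-\bar\nu\Delta u+\nabla P=\rho E,\\
\partial_t(\frac32\theta-\rho)+u\cdot\nabla(\frac32\theta-\rho)-\frac52\bar\kappa\Delta\theta=0,\\
\divg u=0,\quad E=\nabla(\rho+\theta),\quad\divg E=\iota\rho,\quad\int\rho\bd x=0 .
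\end{cases}
\end{equation}
Let $\HH$ be the space of $W=(\rho,u,\theta)\in L^2(\T)$ with $\int\rho=0$. Put $E[W]=\iota\nabla\Delta^{-1}\rho$, and give $\HH$ the inner product $(\cdot,\cdot)$ with norm
\[
\|W\|^2=\int_{\T}\rho^2+|u|^2+\tfrac32\theta^2+|E[W]|^2 .
\]
The acoustic operator $\cA W=(\divg u,\nabla(\rho+\theta)-E[W],\frac23\divg u)$ is skew-adjoint. Its kernel $\HH_0$ is given by the last line of \eqref{nsfp}. Let $\Pi$ be the orthogonal projection onto $\HH_0$. An element $\bar W=(\bar\rho,\bar u,\bar\theta)$ of $\HH_0$ is determined by $(\bar u,\bar\theta)$, and
\begin{equation}\label{pair}
(W,\bar W)=\int_{\T}u\cdot\bar u+(\tfrac32\theta-\rho)\bar\theta\qquad(W\in\HH).
\end{equation}
So $\HH_0^\perp$ consists of the fields with $u$ a gradient and $\theta=\frac23\rho$. There $\cA^2=\frac53\Delta-\iota$, and $\cA^{-1}$ is a bounded Fourier multiplier. Define
\begin{align*}
\fb(W;\bar W)&=\int_{\T}u\otimes u:\nabla\bar u+\rho E[W]\cdot\bar u+\tfrac52\theta u\cdot\nabla\bar\theta+\bar\theta\,u\cdot E[W],\\
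\fa_{\bar\nu,\bar\kappa}(W,\bar W)&=-\int_{\T}\bar\nu\,u\cdot\Delta\bar u+\tfrac52\bar\kappa\,\theta\Delta\bar\theta .
\end{align*}
A \emph{test field} is a map $\bar W:[0,T]\to\HH_0$ with $\|\bar W\|_{C^3}:=\|(\bar u,\bar\theta)\|_{C^3([0,T]\times\T)}<\infty$. The weak form of \eqref{nsfp} is that $W(t)\in\HH_0$ and, for all test fields,
\begin{equation}\label{weak}
\frac{\mathrm d}{\mathrm dt}(W,\bar W)=(W,\partial_t\bar W)+\fb(W;\bar W)-\fa_{\bar\nu,\bar\kappa}(W,\bar W).
\end{equation}

\section{Main results}

Fix $K,C_0,T\ge1$. Throughout,
\begin{equation}\label{range}
0<\eps\le\eps_0,\qquad \eps^{2/3}\le\mu\le1,\qquad \delta=\eps^{1/3}\mu^{-1/2}.
\end{equation}
We write $X\lesssim X'$ for $X\le CX'$. We write $X\lessapprox X'$ for $X\le C|\ln\eps|^\ell X'$, and $X=\tO(X')$ for $|X|\lessapprox X'$. Unless stated otherwise, $\eps_0$, $C$ and $\ell$ depend only on $K,C_0,T$.

\subsection{Main results of the deterministic part}
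Let $S_N$ be the projection onto the Fourier modes in $x$ with wave vector $|k|\le N$, and let $S=S_{\eps^{-1/3}}$. Let $U_\eps=(\rho_\eps,u_\eps,\theta_\eps)$ be the moments of $g_\eps$. Their coarse-grained incompressible part is
\[
W_\eps=\Pi SU_\eps .
\]
We abbreviate $\fa=\fa_{\mu\nu,\mu\kappa}$.

\begin{theorem}[Convergence rate]\label{thm-rate}
Assume \eqref{kernel} and \eqref{range}, and let $\iota\in\{0,1\}$. Every admissible solution with constant $C_0$ has the following properties, for all $t\in[0,T]$ and all test fields $\bar W$.

(I) (Relaxation.) For all $N\ge1$,
\[
\|g_\eps-S\cP g_\eps\|_{L^2(0,T;L^1(\hat v^2\M\mathrm dv\mathrm dx))}\lessapprox\delta,\qquad
\|(1-S_N)W_\eps\|_{L^2((0,T)\times\T)}\le\frac C{N\sqrt\mu}+\tO(\delta).
\]

(II) (Fluid equations.)
\[
\Big|(W_\eps,\bar W)\big|_0^t-\int_0^t\big\{(W_\eps,\partial_t\bar W)+\fb(W_\eps;\bar W)-\fa(W_\eps,\bar W)\big\}\Big|\lessapprox\delta\,\|\bar W\|_{C^3}.
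\]

(III) (Energy inequality.) One has $\frac12\|W_\eps(t)\|^2\le\cE(t)+\tO(\delta)$, and
\[
\cE(t)+\int_0^t\big\{2\fa(W_\eps,\bar W)-\fa(\bar W,\bar W)\big\}\le\cE(0)+\tO(\delta)\,\|\bar W\|_{C^3}.
\]
\end{theorem}

\begin{remark}
In the Navier-Stokes scaling $\mu=1$ the error is $C\eps^{1/3}|\ln\eps|^\ell$. For a fixed kernel, (II) controls the time increments of each Fourier coefficient of $W_\eps$, and (I) controls the high modes. So $W_\eps$ is relatively compact in $L^2_{t,x}$ as $\eps\to0$, and every limit point solves \eqref{weak}. Maximizing over $\bar W$ in the limit of (III) gives Leray's energy inequality. This recovers the theorem of \cite{GSR09} for our kernels and solutions. Unlike \cite{GSR09}, we use the momentum law (iii).
\end{remark}

\begin{remark}
The theorem bounds the residual in the fluid equations. For general data one should not expect to bound the distance to a prescribed Leray solution, in view of the computer-assisted non-uniqueness proof on $\R^3$ in \cite{HWY}. When a smooth fluid solution exists, the next theorem bounds the distance.
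\end{remark}

For a test field $\bar W$ put $\bar g=\bar\rho+\bar u\cdot v+\bar\theta\frac{|v|^2-3}2$. Then $\M e^{\eps\bar g}$ is a local Maxwellian. Set
\[
\cH(t)=\frac1{\eps^2}H\big(f(t)\,\big|\,\M e^{\eps\bar g(t)}\big)+\frac12\big\|E(t)-E[\bar W(t)]\big\|_{L^2}^2 .
\]

\begin{theorem}[Stability and Euler limit]\label{thm-stab}
In the setting of Theorem \ref{thm-rate}, let the test field $\bar W$ solve \eqref{nsfp} with any coefficients $\bar\nu,\bar\kappa\ge0$. Then
\begin{equation}\label{stab}
\sup_{t\le T}\Big(\cH(t)+\|(g_\eps-\bar g)(t)\|^2_{L^1(\hat v^2\M\mathrm dv\mathrm dx)}\Big)\le C\Big(\cH(0)+|\mu\nu-\bar\nu|^2+|\mu\kappa-\bar\kappa|^2+\delta|\ln\eps|^\ell\Big),
\end{equation}
where $C$ and $\eps_0$ now depend also on $\|\bar W\|_{C^3}$.

In particular, let $\bar\nu=\bar\kappa=0$, and let the Knudsen number be $\eps^q$ with $1<q<\frac53$. If $\cH(0)\to0$, then $g_\eps\to\bar g$ uniformly on $[0,T]$, and
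\[
\sup_{t\le T}\cH(t)\le C\big(\cH(0)+\eps^{2(q-1)}+\eps^{(5-3q)/6}|\ln\eps|^\ell\big).
\]
\end{theorem}

\begin{remark}
For $\bar\nu=\bar\kappa=0$,~\eqref{nsfp} is the incompressible Euler system coupled to a transported temperature. The energy method gives local smooth solutions for smooth data of any size. When $\iota=1$ the temperature acts back on the flow through $\rho E$.

The range $q\ge5/3$ is left open, and we do not claim that the exponent $1/3$ is optimal. Theorem \ref{thm-rate} allows acoustic waves of order one, whereas in \eqref{stab} they count as initial error.
\end{remark}

\subsection{Main results of the random part}
Let the kernel $b(\cdot,z)$ and the solution $f(\cdot,z)$ depend measurably on a point $z$ of an arbitrary probability space. Then $\nu$, $\kappa$ and $\cH(0)$ are random variables.

\begin{theorem}[Sensitivity]\label{thm-rand}
Assume \eqref{range}. Suppose that almost surely \eqref{kernel} holds and $f$ is admissible with constant $C_0$. Let $\bar W$ be a deterministic test field solving \eqref{nsfp} with $\bar\nu=\mu\,\mathbb E\nu$ and $\bar\kappa=\mu\,\mathbb E\kappa$. With the constants of Theorem \ref{thm-stab},
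\[
\mathbb E\sup_{t\le T}\|(g_\eps-\bar g)(t)\|^2_{L^1(\hat v^2\M\mathrm dv\mathrm dx)}\le C\Big(\mathbb E\cH(0)+\mu^2\operatorname{Var}\nu+\mu^2\operatorname{Var}\kappa+\delta|\ln\eps|^\ell\Big).
\]
\end{theorem}

\section{Analysis of the collision operator}\label{sec-coll}
The estimates of this section are pointwise in $(t,x)$. They hold wherever $D$ and $\int\hat v^2f\bd v$ are finite.

\subsection{Decomposition of the distribution}
We fix the $C^1$ renormalization
\[
\beta(y)=y-1-\tfrac13|y-1|^3\quad(0\le y\le2),\qquad\beta(y)=\tfrac23\quad(y\ge2),
\]
and write
\[
G=1+p+\eta,\qquad p=\beta(G),\qquad\gamma=\sqrt G-1,\qquad n=|\gamma|_2^2,\qquad\bar n=\min(n,1).
\]
The discarded part $\eta$ is nonnegative. It equals $\frac13|G-1|^3$ for $G\le2$, and $G-\frac53$ for $G\ge2$. One checks directly that
\begin{equation}\label{elem}
\begin{gathered}
|p|\approx\min(|\gamma|,1),\qquad G\le\eta+2,\qquad\gamma^2\lesssim\eta^{2/3}+\eta,\qquad\gamma^2+\eta\lesssim h(G),\\
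|\dot\beta(G)-1|+|G\dot\beta(G)-p-1|\lesssim p^2 .
\end{gathered}
\end{equation}
In particular $|p|_2^2\lesssim\bar n$. The central quantity is
\[
\cS=\big(\det\av{\eta\,(1,v)\otimes(1,v)}\big)^{1/3}.
\]

We need two geometric facts. Let $\Sigma$ denote an affine plane in $\R^3$, and put
\[
m^\sharp(r)=\inf_\Sigma\av{\eta\one_{\dist(v,\Sigma)>r}} .
\]
If $\bar v$ is the mean velocity of $\eta\M$, then $\cS^3=\av\eta\det\av{\eta\,(v-\bar v)\otimes(v-\bar v)}$. Each eigenvalue of the last matrix is at least $r^2m^\sharp(r)$. Therefore
\begin{equation}\label{Slow}
\cS\ge\av\eta^{1/3}r^2m^\sharp(r)\ge r^2m^\sharp(r)^{4/3}.
\end{equation}
Next, for fixed $v,v_*$, the projection of $v'$ on any line is uniformly distributed on an interval of length $|w|$. Therefore
\begin{equation}\label{arch}
\int_{\mathbb S^2}\one_{\dist(v',\Sigma)\le r}\bd\omega\le\frac{2r}{|w|},
\end{equation}
and the same holds for $v'_*$.

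\subsection{Control by the dissipation and the determinant}
Let $\Omega_0$ be the set of $(v,v_*,\omega)$ where $G,G_*,G',G'_*$ are all at most $2$, and let $\Omega_1$ be its complement. Both sets are invariant under the collisional symmetries. The collisions between the bulk and the large values of $G$ are counted by
\[
\mathsf B=\int_{\Omega_1}Y\one_{G\le2}\bd\lambda .
\]

\begin{lemma}\label{lem-key}
With constants depending only on $K$,
\[
\bar n^2+\mathsf B\lesssim D+\cS,\qquad |p^\perp|_2^2+\av{\hat vp^4}\lesssim D+\bar n^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the bound on $\bar n$.} Fix a plane $\Sigma$. Let $\mathcal O=\{\dist(v,\Sigma)>\frac18\}$ and $n_{\mathcal O}=\av{\gamma^2\one_{\mathcal O}}$. We claim that
\begin{equation}\label{claim1}
\bar n\lesssim D+n_{\mathcal O}.
\end{equation}
We may assume $n_{\mathcal O}\le\frac18$. Let $\Xi=\{v,v',v_*'\in\mathcal O,\ |w|\ge1\}$.

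For fixed $v_*$, the set $\{v\in\mathcal O,|w|\ge1\}$ has $\M$-measure at least $\frac12$. Since $G\ge\frac12-\gamma^2$, its $f$-measure is at least $\frac18$. By \eqref{arch}, for each $v$ in this set at least half of the directions $\omega$ give $v',v'_*\in\mathcal O$. Hence
\[
\int_\Xi G\gamma_*^2\,\M\M_*\bd\omega\bd v_*\bd v\ge n/16 .
\]
On the other hand,
\[
\sqrt G\,\gamma_*=(\sqrt Y-\sqrt{Y'})+\gamma'+\gamma'_*+\gamma'\gamma'_*-\gamma .
\]
By the collisional symmetries, the same integral is therefore $\lesssim D+n_{\mathcal O}+n_{\mathcal O}^2$. This proves \eqref{claim1}.

By \eqref{elem} and Jensen's inequality, $\min(n_{\mathcal O},1)\lesssim\av{\eta\one_{\mathcal O}}^{2/3}$. Taking the infimum over $\Sigma$ gives $\bar n\lesssim\min(D,1)+m^\sharp(\frac18)^{2/3}$. Now \eqref{Slow} gives $\bar n^2\lesssim D+\cS$.

\emph{Step 2: the case $n\le n_0$}, where $n_0>0$ is small. We have
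\[
\jump\gamma=\sqrt{Y'}-\sqrt Y-\gamma'\gamma'_*+\gamma\gamma_* .
\]
So \eqref{gap} gives $|\gamma^\perp|_\Lambda^2\lesssim D+n|\gamma|_\Lambda^2\lesssim D+n|\gamma^\perp|_\Lambda^2+n^2$. For $n_0$ small, $|\gamma^\perp|_\Lambda^2\lesssim D+n^2$.

One of $|\gamma^\perp|$, $|\cP\gamma|$ is at least $|\gamma|/2$, so
\[
p^4+(p-2\gamma)^2+G\one_{G>2}\lesssim\min(\gamma^2,\gamma^4)\lesssim(\gamma^\perp)^2+(\cP\gamma)^4 .
\]
It follows that $|p^\perp|_2^2+\av{\hat vp^4}+\av{\hat vG\one_{G>2}}\lesssim D+n^2$. Also $Y\one_{G\le2}\le4+2G_*\one_{G_*>2}$, so the collisional symmetries give $\mathsf B\lesssim\av{\hat vG\one_{G>2}}$. This proves the lemma when $n\le n_0$.

\emph{Step 3: the case $n>n_0$.} The second inequality of the lemma is now trivial, because $p$ is bounded. By Step 1 it suffices to prove $\mathsf B\lesssim1+D+\cS$. Note that \eqref{elem} gives $\av\eta\gtrsim1$, and hence $\varrho\le\av\eta+2\lesssim\av\eta$. For $r>0$ define
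\begin{gather*}
I(r)=\iint_{r<|w|\le2r}\one_{G\le2}ff_*\bd v_*\bd v,\qquad P(r)=\iint_{|w|>r}ff_*\bd v_*\bd v,\\
m(r)=\inf_\Sigma\int_{|v|>r,\ \dist(v,\Sigma)>r}f\bd v,\qquad d(r)=\int_{|w|>r}\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2\bd\omega\bd v_*\bd v .
\end{gather*}
With sums over $r\in2^{\mathbb Z}$, we have
\begin{equation}\label{dyadic}
\mathsf B\lesssim\sum_rrI(r),\qquad\sum_rr\,d(r)\lesssim D,\qquad I(r)\le P(r)\le\varrho^2,\qquad I(r)\lesssim\varrho\min(1,r^3).
\end{equation}
We claim that
\begin{equation}\label{spread}
\varrho\,m(r)\le P(r)\le4m(r/16)^2+4d(r).
\end{equation}
For the first inequality, choose for each $v_*$ a plane through $v_*$. For the second, fix $\Sigma$ and now let $\mathcal O=\{|v|>r/16,\ \dist(v,\Sigma)>r/16\}$. Its complement lies in two slabs of half-width $r/16$. If $|w|>r$, then by \eqref{arch} at least half of the directions $\omega$ give $v',v'_*\in\mathcal O$. Integrate
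\[
ff_*\le2f'f'_*+2\big(\sqrt{f'f'_*}-\sqrt{ff_*}\big)^2
\]
over these collisions. The result is $\frac12P(r)\le2(\int_{\mathcal O}f)^2+2d(r)$, which proves \eqref{spread}.

The radii with $I(r)\le32\,d(r/16)$ contribute $O(D)$ to $\sum rI(r)$. For the other radii, $4d(r)\le4d(r/16)\le I(r)/8$, and we use \eqref{spread} twice. At radius $r$ it gives $m(r/16)\ge\frac14\sqrt{I(r)}$. At radius $r/16$ it then gives
\[
\tfrac14\varrho\sqrt{I(r)}\le4m(r/256)^2+\tfrac18I(r).
\]
Since $I(r)\le\varrho\sqrt{I(r)}$ and $G\le\eta+2$, we obtain
\[
\varrho\sqrt{I(r)}\le32\,m(r/256)^2\lesssim m^\sharp(r/256)^2+e^{-cr^2}.
\]
If the second term on the right is the larger, then $I(r)\lesssim e^{-cr^2}$. Otherwise \eqref{Slow} gives $I(r)^{1/4}\lesssim\varrho^{-1/2}\av\eta^{-1/3}r^{-2}\cS$. We estimate $I(r)^{3/4}$ by the last bound in \eqref{dyadic} and find
\[
rI(r)\lesssim\varrho^{1/4}\av\eta^{-1/3}\min(r^{-1},r^{5/4})\,\cS\lesssim\min(r^{-1},r^{5/4})\,\cS .
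\]
Summing over $r\in2^{\mathbb Z}$ finishes the proof.
\end{proof}

\subsection{Moments of the renormalized collision operator}
Let $\chi(v)$ be a smooth cutoff with $0\le\chi\le1$ and $|\nabla\chi|\le1$, equal to $1$ for $|v|\le|\ln\eps|$ and to $0$ for $|v|\ge2|\ln\eps|$. Set
\[
\cC[\varphi]=\int\dot\beta(G)\chi\varphi\,\Q(f,f)\bd v,\qquad Z=D+\cS+\eps^4 .
\]
Since
\begin{equation}\label{YY}
|Y'-Y|\le(\sqrt{Y'}-\sqrt Y)^2+2\sqrt Y\,|\sqrt{Y'}-\sqrt Y|
\end{equation}
and $\dot\beta(G)=0$ for $G\ge2$, the integral converges absolutely. For $\varphi$ of polynomial growth it is $\tO(D+\int\hat vf\bd v)$.

Polynomial weights cost only logarithms. Indeed, splitting at $|v|=|\ln\eps|$ shows that $\av{\hat v^j|g|}\lessapprox\av{|g|}+\eps^8\|g\|_{L^\infty}$ for each fixed $j$.

\begin{lemma}\label{lem-C}
Let $|\varphi|\le\hat v^j$. With constants depending also on $j$,
\begin{align}
|\cC[\varphi]|&\lessapprox\sqrt{DZ}\qquad\text{if }\varphi\in\Ker\cL,\label{C1}\\
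|\cC[\varphi]|&\le\sqrt{D\av{\varphi\cL\varphi}}+\tO\big(\sqrt{D(\bar n+Z)}\big),\label{C2}\\
\cC[\varphi]&=-\av{p\,\cL\varphi}+\tfrac12\av{(\cP p)^2\cL\varphi}+\tO\big(Z+\sqrt{\bar nZ}\big).\label{C3}
\end{align}
\end{lemma}

\begin{proof}
We have $\cC[\varphi]=\int(Y'-Y)\dot\beta(G)\chi\varphi\bd\lambda$. By \eqref{YY}, the integral over $\Omega_1$ is $\tO(D+\sqrt{D\mathsf B})$. On $\Omega_0$ we have $|Y'-Y|\le4|\sqrt{Y'}-\sqrt Y|$. So, by \eqref{elem}, replacing $\dot\beta(G)\chi$ by $1$ there costs $\tO(\sqrt D(\av{\hat vp^4}^{1/2}+\eps^2))$. Lemma \ref{lem-key} now gives
\begin{equation}\label{C0}
\cC[\varphi]+\tO(\sqrt{DZ})=\int_{\Omega_0}(Y'-Y)\varphi\bd\lambda=-\frac14\int_{\Omega_0}(Y'-Y)\jump\varphi\bd\lambda .
\end{equation}
This proves \eqref{C1}.

Let $\hat p=|p|+|p_*|+|p'|+|p'_*|$. On $\Omega_0$ we have $|Y'-Y|\le(2+C\hat p)|\sqrt{Y'}-\sqrt Y|$. The Cauchy--Schwarz inequality in \eqref{C0} then gives \eqref{C2}.

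Finally, $G=1+p+O(|p|^3)$ when $G\le2$, and $\hat p\ge\frac23$ on $\Omega_1$. Hence, everywhere,
\[
(Y'-Y)\one_{\Omega_0}=\jump p+p'p'_*-pp_*+O(\hat p^3).
\]
Insert this in the middle expression of \eqref{C0}. The first term gives $-\av{p\cL\varphi}$. The last gives $\tO(|p|_2\av{p^4}^{1/2}+\eps^4)$. In the quadratic term, replacing $p$ by $a=\cP p$ costs $O(|p|_2|p^\perp|_2)$. Since $a'+a'_*=a+a_*$, we have $a'a'_*-aa_*=-\frac12\jump{a^2}$. Together with Lemma \ref{lem-key}, this proves \eqref{C3}.
\end{proof}

\section{A priori estimates of the nonlinear system}\label{sec-apriori}
In this section and in Section \ref{sec-rate}, $\iint$, $L^1_{t,x}$ and $L^2_{t,x}$ refer to $(0,T)\times\T$.

\subsection{The moment equations}
Put $g^\flat=\chi p/\eps$, and let $U^\flat=(\rho^\flat,u^\flat,\theta^\flat)$ be its moments. The entropy inequality and \eqref{elem} give
\begin{equation}\label{basic}
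\iint D\lesssim\mu\eps^4,\qquad\sup_t\int_{\T}\big(\eps^{-2}n+|g^\flat|_2^2+|E|^2\big)\lesssim1 .
\end{equation}
We also have $g_\eps-g^\flat=\eps^{-1}(\eta+(1-\chi)p)$. Use $\eta\lesssim h(G)$ for $|v|\le|\ln\eps|$, and Young's inequality $|v|^2G\le4h(G)+4e^{|v|^2/4}$ for larger $v$. This gives
\begin{equation}\label{sharp}
\sup_t\int_{\T}\av{\hat v^2\eta}\lessapprox\eps^2,\qquad\sup_t\int_{\T}\av{\hat v^2|g_\eps-g^\flat|}\lessapprox\eps .
\end{equation}
Let $\varphi(v)$ and $\nabla\varphi$ have polynomial growth. Testing Definition \ref{def}(i) with $\chi\varphi/\eps^2$ and using \eqref{elem}, we get
\begin{equation}\label{mom}
\partial_t\av{\varphi g^\flat}+\frac1\eps\divg\av{v\varphi g^\flat}=\frac{\cC[\varphi]}{\mu\eps^3}+\frac1\eps E\cdot\av{v\varphi}+E\cdot\av{g^\flat\nabla\varphi}+r_\varphi,\qquad|r_\varphi|\lessapprox\frac{|E|}\eps(\bar n+\eps^2).
\end{equation}
Since $p$ and $G\dot\beta(G)$ are bounded, the sum of the last three terms is $O(|E|/\eps)$.

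\subsection{Compensated integrability}
We use the following theorem of Serre \cite{Se18,Se19}. Let $\mathbf A$ be an integrable, compactly supported field of symmetric positive semidefinite $4\times4$ matrices on $\R^4$. If its row-wise divergence is a finite measure, then
\begin{equation}\label{serre}
\int_{\R^4}(\det\mathbf A)^{1/3}\le C\,\|\operatorname{Div}\mathbf A\|_{\mathcal M}^{4/3},
\end{equation}
where $\|\cdot\|_{\mathcal M}$ is the total variation and $C$ is an absolute constant.

\begin{lemma}\label{lem-Z}
$\displaystyle\iint Z\lessapprox\eps^{8/3}$.
\end{lemma}

\begin{remark}
The entropy bound alone gives $\iint(\bar n^2+\mathsf B)\lessapprox\eps^2$. The additional factor $\eps^{2/3}$ takes the place of the equi-integrability theorem of \cite{GSR04,GSR09}.
\end{remark}

\begin{proof}
\emph{Step 1: a periodic form of \eqref{serre}.} Let $\mathbf A\ge0$ be smooth on $[0,\tau]\times\T$, with $\|\mathbf A(s)\|_{L^1(\T)}\le m$ for all $s$. Split $[0,\tau]$ into at most $1+\tau+\|\operatorname{Div}\mathbf A\|_{L^1}/m$ intervals $I$ such that
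\[
m|I|+\|\operatorname{Div}\mathbf A\|_{L^1(I\times\T)}\le m .
\]
Fix $0\le\zeta\in C_c^\infty(\R^3)$ equal to one on a period cell. Then $\|\operatorname{Div}(\one_I\zeta\mathbf A)\|_{\mathcal M}\le Cm$, including the jumps at the ends of $I$. Applying \eqref{serre} on each interval and summing gives
\begin{equation}\label{serre2}
\int_0^\tau\!\!\int_{\T}(\det\mathbf A)^{1/3}\le Cm^{1/3}\big(m+m\tau+\|\operatorname{Div}\mathbf A\|_{L^1}\big).
\end{equation}

\emph{Step 2: the tensor of the discarded part.} Set
\[
f^\sharp=f-\eps\M g^\flat+(1-2\chi)\M=\M\big(\eta+(1-\chi)(p+2)\big).
\]
Since $p\ge-\frac43$, we have $f^\sharp\ge\M\eta$. Define
\[
\mathbf A=\int f^\sharp\,(1,v)\otimes(1,v)\bd v+\begin{pmatrix}0&0\\0&\mathfrak m\end{pmatrix}\ \ge\ \av{\eta\,(1,v)\otimes(1,v)} .
\]
By \eqref{sharp} and Definition \ref{def}(iii), $\|\mathbf A(t)\|_{\mathcal M(\T)}\lessapprox\eps^2$.

Write $\partial=(\eps\partial_t,\nabla_x)$. Subtract $\eps^2$ times \eqref{mom}, with $\varphi=1$ and $\varphi=v$, from the two laws in (iii). The terms $\eps E$ cancel, and we obtain
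\[
\partial\cdot\mathbf A=-\frac1{\mu\eps}\big(\cC[1],\cC[v]\big)+\big(-\eps^2r_1,\ \mathfrak r-\eps^2\rho^\flat E-\eps^2r_v\big).
\]
The last vector has total variation $\tO(\eps^2)$, by \eqref{basic} and $\bar n^2\le n$. So \eqref{C1} and \eqref{basic} give
\[
\|\partial\cdot\mathbf A\|_{\mathcal M((0,T)\times\T)}\lessapprox\eps^2+\frac{\eps}{\sqrt\mu}\Big(\iint Z\Big)^{1/2}.
\]
The left side is finite in any case, because $\cC[\varphi]\in L^1_{t,x}$.

\emph{Step 3: conclusion.} Mollify $\mathbf A$ in $(t,x)$, and apply \eqref{serre2} in the variable $s=t/\eps$ on compact subintervals of $(0,T/\eps)$. The determinant is monotone on positive semidefinite matrices. So Fatou's lemma gives
\[
\iint\cS\lessapprox\eps^{2/3}\big(\eps^2+\|\partial\cdot\mathbf A\|_{\mathcal M((0,T)\times\T)}\big)<\infty .
\]
Hence $\iint Z\lessapprox\eps^{8/3}+\eps^{5/3}\mu^{-1/2}(\iint Z)^{1/2}$. It follows that $\iint Z\lessapprox\eps^{8/3}+\eps^{10/3}/\mu$, and $\mu\ge\eps^{2/3}$ finishes the proof.
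\end{proof}

Lemmas \ref{lem-key} and \ref{lem-Z}, together with \eqref{basic} and the Cauchy--Schwarz inequality, give
\begin{equation}\label{errors}
\frac1{\mu\eps^3}\iint\sqrt{DZ}+\frac1{\eps^2}\iint\big(Z+\sqrt{\bar nZ}\big)+\iint|r_\varphi|+\Big(\iint|(g^\flat)^\perp|_2^2\Big)^{1/2}\lessapprox\delta .
\end{equation}
In particular, by \eqref{C1}, the conservation defects in \eqref{mom} are $\tO(\delta)$ in $L^1_{t,x}$.

\subsection{Spatial regularity of the moments}

\begin{lemma}\label{lem-reg}
For all $N\ge1$, $\ \|(1-S_N)U^\flat\|_{L^2_{t,x}}\le CN^{-1}\mu^{-1/2}+\tO(\delta)$.
\end{lemma}

\begin{proof}
Let $\zeta(t)$ be a Lipschitz cutoff supported in $[0,T]$, equal to one on $[\eps,T-\eps]$, with $0\le\zeta\le1$ and $|\zeta'|\le1/\eps$. Put $X=\zeta U^\flat$ on $\R\times\T$. Then $|X|\lesssim1/\eps$ and $\|X-U^\flat\|_{L^2_{t,x}}\lesssim\eps^{1/2}$.

Let $\varphi$ run over the monomials of degree at most three. Multiply \eqref{mom} by $\eps\zeta$, and split $g^\flat=\cP g^\flat+(g^\flat)^\perp$ on the left. We obtain a first order system with constant coefficients,
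\[
\mathsf L(\partial)X=s_1+s_2+\partial\cdot s_3,\qquad \partial=(\eps\partial_t,\nabla_x),
\]
where $s_3$ consists of moments of $\zeta(g^\flat)^\perp$. From \eqref{C2} and $\bar n\lesssim\sqrt Z$ we have $|\cC[\varphi]|\le C\sqrt D+\tO(\sqrt{DZ})$. We put the first part of the collision term, the force terms and the term with $\zeta'$ in $s_1$, and the rest in $s_2$. By \eqref{basic} and \eqref{errors},
\[
\|s_1\|_{L^2}\lesssim\mu^{-1/2},\qquad\|s_2\|_{L^1}\lessapprox\eps\delta,\qquad\|s_3\|_{L^2}\lessapprox\delta .
\]

For $\xi=(\xi_0,\xi')\in\R^4$, the symbol $\mathsf L(\xi)$ sends $(\rho,u,\theta)$ to the averages
\[
\big\langle\varphi\,(\xi_0+v\cdot\xi')\big(\rho+u\cdot v+\theta\tfrac{|v|^2-3}2\big)\big\rangle .
\]
It is injective for $\xi\ne0$, because a product of nonzero polynomials is nonzero. So it has a left inverse $\mathsf P(\xi)$ which is smooth and homogeneous of degree $-1$.

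Let $\Psi$ be smooth, supported in the unit ball of $\R^4$, and equal to one near $0$. Let $X_N$ be the image of $X$ under the multiplier $1-\Psi(\xi/N)$, where $\xi$ is dual to $(t/\eps,x)$. The dyadic piece of $\mathsf P$ at frequency $2^j$ has a kernel of $L^1$ norm $O(2^{-j})$. So the multiplier $(1-\Psi(\xi/N))\mathsf P(\xi)$ has norm $O(1/N)$ on $L^1$ and on $L^2$. Its product with $\xi$ is bounded on $L^2$. Thus $X_N=X'+X''$ with
\[
\|X'\|_{L^2}\le CN^{-1}\mu^{-1/2}+\tO(\delta),\qquad\|X''\|_{L^1}\lessapprox\eps\delta/N .
\]
Since $|X_N|\lesssim1/\eps$, we get $\|X_N\|_{L^2}^2\le\|X_N\|_{L^2}\|X'\|_{L^2}+\tO(\delta/N)$. Hence $\|X_N\|_{L^2}\le CN^{-1}\mu^{-1/2}+\tO(\delta)$. Finally, $(1-S_N)X=(1-S_N)X_N$.
\end{proof}

\section{Construction of admissible solutions}\label{sec-exist}
This section only explains why admissible solutions exist; it is not used later. For $\iota=0$ we refer to \cite{DL,LM}. Let $\iota=1$.

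We take as known the standard construction of renormalized solutions \cite{DL,Lions,Mi}, which is unchanged on the torus. One solves regularized problems with a truncated collision operator and a mollified field
\[
\eps E=\zeta*\zeta*\nabla\Delta^{-1}(\varrho-1),
\]
where $\zeta\ge0$ is a radial mollifier. These solutions obey the local balances of mass and momentum and the entropy inequality. A subsequence converges weakly in $L^1$ to a function satisfying (i), (ii) and the mass law in (iii).

\begin{lemma}
If $\eps^2(1+\cE(0))\le1$, every such limit is admissible with $C_0=C(1+\cE(0))$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $m=\eps^2(1+\cE(0))$. The regularized solutions satisfy
\[
H(f|\M)+\tfrac12\|\zeta*\nabla\Delta^{-1}\varrho\|_{L^2}^2\le m .
\]
Write $\varrho=1+\varrho_1+\varrho_2$ with $\varrho_2=(\varrho-2)_+$, so that $|\varrho_1|\le1$. By Jensen's inequality $\int h(\varrho)\le m$. Therefore
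\[
\|\varrho_1\|_{L^2}^2+\|\varrho_2\|_{L^1}+\|\zeta*\nabla\Delta^{-1}\varrho_2\|_{L^2}^2\le Cm .
\]
Let $F_i=\zeta*\zeta*\nabla\Delta^{-1}\varrho_i$, and note that $\|F_1\|_{L^\infty}\le C$. The force is
\[
\eps\varrho E=\eps E+(\eps\varrho_1E+\varrho_2F_1)+\varrho_2F_2 ,
\]
and the bracket is $O(m)$ in $L^1$.

For the last term we use the positive stress tensor of a repulsive pair force, as in \cite{Se19}. Let $\Phi=\zeta*\zeta*(4\pi|y|)^{-1}$. It is radial and decreasing, and $|y||\nabla\Phi|\le\Phi$ by Newton's theorem. The mollified periodic Green function of $-\Delta$ and its gradient differ from $\Phi\one_{|y|<1/4}$ and $(\nabla\Phi)\one_{|y|<1/4}$ by uniformly bounded functions. Symmetrizing in the two interacting points gives $\varrho_2F_2=-\divg\mathsf T+O(m\varrho_2)$, where
\[
\mathsf T(x)=\frac12\int_{|y|<1/4}\int_0^1\frac{y\otimes y}{|y|}|\nabla\Phi(y)|\,\varrho_2(x+sy)\,\varrho_2(x-(1-s)y)\bd s\bd y\ \ge0 .
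\]
Moreover $\int\operatorname{tr}\mathsf T\le\frac12\|\zeta*\nabla\Delta^{-1}\varrho_2\|_{L^2}^2+Cm^2\le Cm$.

So the regularized solutions satisfy (iii) uniformly, and we pass to weak limits of measures. The tensor $\int v\otimes vf\bd v$ may leave an additional positive semidefinite defect. Its trace has mass at most $4m$, because $|v|^2G\le4h(G)+4e^{|v|^2/4}$.
\end{proof}

\section{The convergence rate of $g_\eps$}\label{sec-rate}
We now prove Theorem \ref{thm-rate}. Set
\[
U=\Big(\rho^\flat-\int_{\T}\rho^\flat,\ u^\flat,\ \theta^\flat\Big)\in\HH,\qquad V=SU,\qquad V_0=\Pi V,\qquad V_1=V-V_0 .
\]
The norm of $S$ from $L^1$ to $L^2$, and from $L^2$ to $L^\infty$, is $O(\eps^{-1/2})$. The operator $\nabla\Delta^{-1}$ is bounded on $L^1(\T)$, and $\int\rho_\eps=0$. So \eqref{sharp} gives, uniformly in $t$,
\begin{equation}\label{close}
\|U_\eps-U\|_{L^1}+\|U^\flat-U\|_{L^\infty}+\|E-E[U]\|_{L^1}\lessapprox\eps,\qquad\|SU_\eps-V\|+\|W_\eps-V_0\|\lessapprox\eps^{1/2}.
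\end{equation}
Let $\mathcal X=L^\infty_tL^2_x\cap L^2_tH^1_x$. Using \eqref{basic} and summing Lemma \ref{lem-reg} over dyadic $N\le\eps^{-1/3}$, we get
\begin{equation}\label{Vb}
\sup_t\|U\|\lesssim1,\qquad\|U-V\|_{L^2_{t,x}}\lessapprox\delta,\qquad\|V\|_{\mathcal X}\lessapprox\mu^{-1/2}.
\end{equation}
Until the end of Section \ref{sec-waves}, all errors are linear in $\bar W$, so we normalize $\|\bar W\|_{C^3}=1$.

\subsection{Conservation laws and fluxes}
Put $F_A=\eps^{-1}\av{Ag^\flat}$ and $F_B=\eps^{-1}\av{Bg^\flat}$. Take $\varphi=1$, $v$ and $\frac{|v|^2-5}2$ in \eqref{mom}. By \eqref{C1} and \eqref{errors}, up to terms which are $\tO(\delta)$ in $L^1_{t,x}$,
\begin{equation}\label{laws}
\begin{aligned}
\partial_t\rho^\flat+\eps^{-1}\divg u^\flat&=0,\\
\partial_tu^\flat+\eps^{-1}\big(\nabla(\rho^\flat+\theta^\flat)-E\big)+\divg F_A&=\rho^\flat E,\\
\partial_t(\tfrac32\theta^\flat-\rho^\flat)+\divg F_B&=u^\flat\cdot E .
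\end{aligned}
\end{equation}
Next use \eqref{C3} with $\varphi=\hat A$ and $\varphi=\hat B$, and compute the Gaussian averages. Up to errors of the same kind,
\begin{equation}\label{flux}
F_A=u^\flat\otimes u^\flat-\tfrac13|u^\flat|^2I-\eps^{-2}\cC[\hat A],\qquad F_B=\tfrac52\theta^\flat u^\flat-\eps^{-2}\cC[\hat B].
\end{equation}

For $\varphi=\hat A,\hat B$ we have $\av{v\varphi}=0$. So \eqref{mom} reads, up to $\tO(\eps)$ in $L^1_{t,x}$,
\[
\eps^{-2}\cC[\varphi]=\mu\av{\varphi\,(A:\nabla u^\flat+B\cdot\nabla\theta^\flat)}+\mu\eps\,\partial_t\av{\varphi g^\flat}+\mu\divg\av{v\varphi(g^\flat)^\perp}.
\]
Let $\bar\varphi=\hat A:\nabla\bar u+\hat B\cdot\nabla\bar\theta$. Test the last identity with $\nabla\bar u$ and $\nabla\bar\theta$. By \eqref{iso} and \eqref{errors},
\begin{equation}\label{visc}
\eps^{-2}\int_0^t\!\!\int_{\T}\cC[\bar\varphi]=\int_0^t\fa(U,\bar W)+\tO(\delta).
\end{equation}

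On the right of \eqref{laws} we may replace $E$ by $E[U]$, since
\[
\iint|U||E-E[U]|\le\|U-V\|_{L^2_{t,x}}\|E-E[U]\|_{L^2_{t,x}}+\|V\|_{L^\infty}\|E-E[U]\|_{L^1_{t,x}}\lessapprox\delta .
\]
Now test the last two equations of \eqref{laws} with $\bar u$ and $\bar\theta$. The term of order $1/\eps$ is a gradient and drops out. By \eqref{pair} and \eqref{flux},
\begin{equation}\label{weakU}
(U,\bar W)\big|_0^t=\int_0^t\big\{(U,\partial_t\bar W)+\fb(U;\bar W)\big\}-\eps^{-2}\int_0^t\!\!\int_{\T}\cC[\bar\varphi]+\tO(\delta).
\end{equation}

\subsection{The acoustic waves}\label{sec-waves}
The next lemma is a quantitative form of the local method of Lions and Masmoudi \cite{LM99}; see \cite{ASR} for the version with fields.

\begin{lemma}\label{lem-waves}
For all $t\in[0,T]$,
\[
\Big|\int_0^t\big\{\fb(U;\bar W)-\fb(W_\eps;\bar W)\big\}\Big|+\Big|\int_0^t\fa(U-W_\eps,\bar W)\Big|\lessapprox\delta .
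\]
\end{lemma}

\begin{proof}
By \eqref{close} and \eqref{Vb}, we may replace $U$ by $V$ and $W_\eps$ by $V_0$.

Lemma \ref{lem-key} gives $|F_A|+|F_B|\lesssim\eps^{-2}(\sqrt D+\bar n)+1$. So the fluxes are bounded in $L^2_tL^1_x$. From \eqref{laws} and \eqref{close} we deduce
\[
\partial_tU+\eps^{-1}\cA U=F_0+\divg F_1,\qquad\|F_0\|_{L^1_{t,x}}+\|F_1\|_{L^2_tL^1_x}\lessapprox1 .
\]
Let $\mathcal Y=L^1_tL^2_x+L^2_tH^{-1}_x$. Applying $S$, and then $\Pi$ and $1-\Pi$, gives
\begin{equation}\label{osc}
\partial_tV_0=R_0,\qquad\cA V_1=-\eps\partial_tV_1+\eps R_1,\qquad\|R_0\|_{\mathcal Y}+\|R_1\|_{\mathcal Y}\lessapprox\eps^{-1/2}.
\end{equation}
By \eqref{Vb}, the integral of a component of $\eps R_i$ times a component of $V_j$ or $\cA^{-1}V_1$, against a function bounded in $C^1$, is
\begin{equation}\label{prod}
\tO(\eps^{1/2}\mu^{-1/2})=\tO(\delta).
\end{equation}

First consider $\fa(V_1,\bar W)$, and the terms of $\fb(V;\bar W)$ which are bilinear in $V_0$ and $V_1$. Substitute $V_1=-\eps\partial_t\cA^{-1}V_1+\eps\cA^{-1}R_1$ and integrate by parts in time. The boundary terms and the terms with $\partial_t\bar W$ are $O(\eps)$. The others are bounded as in \eqref{prod}.

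It remains to treat $\fb(V_1;\bar W)$. Write $V_1=(\rho_1,u_1,\frac23\rho_1)$, where $u_1$ is a gradient. The first two components of $\cA V_1$ are $\divg u_1$ and $\mathsf F=\frac53\nabla\rho_1-E[V_1]$. Both $u_1\cdot\nabla u_1$ and $\rho_1\nabla\rho_1$ are gradients, so integration by parts gives
\[
\fb(V_1;\bar W)=-\int_{\T}\bar u\cdot(u_1\divg u_1+\rho_1\mathsf F)+\bar\theta\,\big(\tfrac53\rho_1\divg u_1+u_1\cdot\mathsf F\big).
\]
By \eqref{osc}, up to terms of the type \eqref{prod}, this equals
\[
\eps\int_{\T}\bar u\cdot\partial_t(\rho_1u_1)+\bar\theta\,\partial_t\big(\tfrac56\rho_1^2+\tfrac12|u_1|^2\big).
\]
The time integral of the last expression is $O(\eps)$.
\end{proof}

\subsection{The final proof of Theorem \ref{thm-rate}}
\emph{Proof of (I).} Write
\[
g_\eps-S\cP g_\eps=(g_\eps-g^\flat)+(g^\flat)^\perp+(1-S)\cP g^\flat+S\cP(g^\flat-g_\eps).
\]
The first estimate follows from \eqref{sharp}, \eqref{errors} and Lemma \ref{lem-reg}. The second follows from Lemma \ref{lem-reg} and \eqref{close}, since $\Pi$ is a bounded Fourier multiplier.

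\emph{Proof of (II).} Because $\bar W(t)\in\HH_0$, at every time
\[
(U-W_\eps,\bar W)=(U,(1-S)\bar W)+(V_0-W_\eps,\bar W)=\tO(\delta)\|\bar W\|_{C^3}.
\]
The same holds with $\partial_t\bar W$ in place of $\bar W$. Now combine \eqref{weakU}, \eqref{visc} and Lemma \ref{lem-waves}.

\emph{Proof of (III).} Let $y=S\cP g_\eps$. By \eqref{close} and \eqref{Vb}, its moments are $O(1)$ in $L^2_x$, and hence $O(\eps^{-1/2})$ in $L^\infty_x$. Young's inequality gives
\[
\eps^{-2}h(G)\ge g_\eps y-\eps^{-2}(e^{\eps y}-1-\eps y)\ge g_\eps y-\tfrac12y^2-\eps|y|^3e^{\eps|y|}.
\]
Integrate against $\M\bd v\bd x$, and add $\frac12\|E\|_{L^2}^2\ge\frac12\|SE\|_{L^2}^2$. This gives
\[
\cE(t)+C\eps^{1/2}\ge\tfrac12\|SU_\eps\|^2\ge\tfrac12\|W_\eps\|^2 .
\]

For the dissipation, \eqref{C2} gives
\[
\frac2{\eps^2}\cC[\bar\varphi]\le\frac D{\mu\eps^4}+\mu\av{\bar\varphi\cL\bar\varphi}+\tO\big(\eps^{-2}\sqrt{D(\bar n+Z)}\big)\|\bar W\|_{C^3}.
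\]
The last term has integral $\tO(\eps)\|\bar W\|_{C^3}$. By \eqref{iso}, $\mu\int_{\T}\av{\bar\varphi\cL\bar\varphi}=\fa(\bar W,\bar W)$. So \eqref{visc} and Lemma \ref{lem-waves} yield
\[
\int_0^t\big\{2\fa(W_\eps,\bar W)-\fa(\bar W,\bar W)\big\}\le\frac1{\mu\eps^4}\int_0^t\!\!\int_{\T}D+\tO(\delta)\|\bar W\|_{C^3}.
\]
The entropy inequality completes the proof. \qed

\section{Stability and random inputs}

\subsection{Proof of Theorem \ref{thm-stab}}
Constants may now depend on $\|\bar W\|_{C^3}$. We use the modulated entropy argument, as in \cite{LM,SR03}. The identity
\[
H(f|\M e^{\eps\bar g})=H(f|\M)-\eps^2\int_{\T}\av{g_\eps\bar g}+\int_{\T}\av{e^{\eps\bar g}-1-\eps\bar g}
\]
gives $\cH=\cE-(U_\eps,\bar W)+\frac12\|\bar W\|^2+O(\eps)$. Here the pairing is given by \eqref{pair}, and $U_\eps$ is bounded in $L^1_x$. Moreover
\[
\|(1-S)(\bar u,\bar\theta)\|_{L^\infty}\lesssim\eps^{1/2}\|(\bar u,\bar\theta)\|_{H^3}.
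\]
Hence $(U_\eps,\bar W)=(W_\eps,\bar W)+O(\eps^{1/2})$. With the first part of (III), we obtain
\begin{equation}\label{mod}
\cH=\cE-(W_\eps,\bar W)+\tfrac12\|\bar W\|^2+O(\delta),\qquad\tfrac12\|W_\eps-\bar W\|^2\le\cH+\tO(\delta).
\end{equation}
In particular $\cH\lesssim1$.

For a $C^1$ field $W\in\HH_0$, integration by parts gives
\[
\fb(W;W)=\int_{\T}\rho\,u\cdot\nabla\theta+(\tfrac32\theta-\rho)\,u\cdot\nabla\theta=0 .
\]
Apply this to $\bar W+sW_\eps$ and take the coefficient of $s$. The result is
\[
\fb(W_\eps;\bar W)+\fb(\bar W;W_\eps)=\fb(W_\eps-\bar W;\bar W).
\]
Put $\bar\fa=\fa_{\bar\nu,\bar\kappa}$. Since $\bar W$ solves \eqref{nsfp},
\[
(W_\eps,\partial_t\bar W)=\fb(\bar W;W_\eps)-\bar\fa(W_\eps,\bar W),\qquad\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|\bar W\|^2=-\bar\fa(\bar W,\bar W).
\]
Insert these identities, (II) and (III) in \eqref{mod}. We find
\[
\cH(t)\le\cH(0)+\int_0^t\big\{(\bar\fa-\fa)(W_\eps-\bar W,\bar W)-\fb(W_\eps-\bar W;\bar W)\big\}+\tO(\delta).
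\]
All derivatives in the integrand fall on the last argument $\bar W$. So the integrand is
\[
\lesssim\|W_\eps-\bar W\|^2+|\mu\nu-\bar\nu|^2+|\mu\kappa-\bar\kappa|^2 .
\]
By \eqref{mod} and Gr\"onwall's inequality, $\cH$ satisfies the bound in \eqref{stab}.

For the norm in \eqref{stab}, use Young's inequality $\tau\hat v^2|y-1|\le h(y)+e^{\tau\hat v^2}-1-\tau\hat v^2$, with $y=Ge^{-\eps\bar g}$ and $\tau=\eps(\cH^{1/2}+\eps)$. It gives
\[
\iint\hat v^2|f-\M e^{\eps\bar g}|\bd v\bd x\lesssim\eps(\cH^{1/2}+\eps).
\]
Hence $\|g_\eps-\bar g\|_{L^1(\hat v^2\M\mathrm dv\mathrm dx)}\lesssim\cH^{1/2}+\eps$, and \eqref{stab} is proved.

For the Euler limit, take $\mu=\eps^{q-1}$. Then $\delta=\eps^{(5-3q)/6}$, and $\nu,\kappa\lesssim1$ by \eqref{gap}. \qed

\subsection{Proof of Theorem \ref{thm-rand}}
The constants in \eqref{stab} depend on the kernel only through $K$, and on the solution only through $C_0$. So they do not depend on $z$. Apply \eqref{stab} for almost every $z$ and take expectations. \qed

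\appendix
\section{Analysis of $\hat A$ and $\hat B$}
The polynomial growth of $\hat A$ and $\hat B$ is known for hard potentials \cite{GSR05}. We include a proof which also covers their gradients and is uniform under \eqref{kernel}.

\begin{lemma}\label{lem-app}
There are $C$ and $j$, depending only on $K$, such that $|\hat A|+|\hat B|+|\nabla\hat A|+|\nabla\hat B|\le C\hat v^j$.
\end{lemma}

\begin{proof}
Let $k\ge4K^2$ be an integer. We claim that if $|\varphi|_\Lambda<\infty$, $|\cP\varphi|_2\le1$ and $|\cL\varphi|\le1+|v|^{2k}$, then $|\varphi|\le C(1+|v|^{2k})$, with $C$ depending only on $K$ and $k$.

Let
\[
\Lambda=\int|w|b\,\M_*\bd\omega\bd v_*,\qquad \mathcal K\varphi=K\int(\varphi'+\varphi'_*+\varphi_*)|w|\M_*\bd\omega\bd v_* .
\]
Then $\Lambda\ge K^{-1}\max(|v|,1)$ and $\Lambda|\varphi|\le|\cL\varphi|+\mathcal K|\varphi|$. By \eqref{gap}, $|\varphi|_2\le C$. The kernel of $\M^{1/2}\mathcal K\M^{-1/2}$ is square integrable in one variable, uniformly in the other \cite[Section 7.2]{CIP}. Hence $|\varphi|\le Ce^{|v|^2/4}$.

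Put $e_0=|v|^2+|v_*|^2$. As $\omega$ varies, $|v'|^2$ is uniformly distributed on a subinterval of $[0,e_0]$ centered at $e_0/2$, and so is $|v'_*|^2$. Thus $\int\Psi(|v'|^2)\bd\omega\le e_0^{-1}\int_0^{e_0}\Psi$ for convex $\Psi$. It follows that, as $|v|\to\infty$,
\[
\mathcal K(1+|v|^{2k})\le\Big(\frac{2K}{k+1}+o(1)\Big)|v|^{2k+1},\qquad\mathcal Ke^{|v|^2/3}\le C|v|^{-1}e^{|v|^2/3}.
\]
So there is $R$, independent of $\tau>0$, such that $\psi_\tau=1+|v|^{2k}+\tau e^{|v|^2/3}$ satisfies $\mathcal K\psi_\tau\le\frac12\Lambda\psi_\tau$ for $|v|\ge R$. The number $s_\tau=\sup|\varphi|/\psi_\tau$ is finite. Considering $|v|\le R$ and $|v|\ge R$ separately gives $s_\tau\le C+s_\tau/2$. Letting $\tau\to0$ proves the claim, and with it the bounds on $\hat A$ and $\hat B$.

Now let $\varphi$ be a component of $\hat A$ or $\hat B$, and write $\varphi^y=\varphi(\cdot+y)$ for $|y|\le1$. By translation invariance of the collision rule,
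\[
\cL(\varphi^y-\varphi)=(\cL\varphi)^y-\cL\varphi+\int\jump{\varphi^y}\,|w|b\,(\M^y_*-\M_*)\bd\omega\bd v_* .
\]
This is bounded by $C|y|(1+|v|^{2k+2})$. Moving the translation onto the Gaussian weight shows that $|\cP(\varphi^y-\varphi)|_2\le C|y|$. The claim, with $k+1$ in place of $k$, then bounds the difference quotients of $\varphi$.
\end{proof}

\end{document}
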